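\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Zl}{\overline{\mathbb Z}_\ell}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bS}{\mathbf S}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\let\io=\iota
\let\vhi=\varphi

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
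\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Unipotent monodromy and residual irreducibility]
{Unipotent monodromy and residual irreducibility of automorphic Galois
representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the reductions modulo $\ell$ of the Galois representations attached to
a regular algebraic, polarisable, cuspidal representation $\pi$ of $\GL_n$. For
all but finitely many $\ell$ we show that they have the same conductor as $\pi$,
and that they are irreducible if $\pi$ is square-integrable at some finite
place. In general, irreducibility had been known only for a density one set of
primes or in the presence of a supercuspidal component. When $\pi$ has a
Steinberg component we also prove Larsen's maximality conjecture for the image.
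\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real or CM number field and let $\pi$ be a regular
algebraic, polarisable, cuspidal automorphic representation of
$\GL_n(\mathbb A_F)$, with $n\ge2$. To each prime $\ell$ and each isomorphism
$\io:\CC\to\Ql$ there is attached a semisimple representation
$r_\io:G_F\to\GL_n(\Ql)$. We write $\bar r_\io$ for its semisimplified
reduction, and say that a property holds for \emph{almost all $\io$} if it can
fail only at finitely many primes $\ell$. One expects $\bar r_\io$ to be
irreducible for almost all $\io$. For conjugate self-dual $\pi$ this is part of
a conjecture of Liu, Tian, Xiao, Zhang and Zhu \cite[Conj.~4.2.1]{LTXZZ}. We
prove it under the local hypothesis of Harris and Taylor \cite{HT}:

\begin{thmA}   \label{thm:irr}
 Assume that $\pi_v$ is essentially square-integrable for some finite place $v$
 of $F$. Then for almost all $\io$ the representation $\bar r_\io$ is
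 irreducible, and so is its restriction to $G_{F(\zeta_\ell)}$.
\end{thmA}

\noindent
The main step is a result on ramification which needs no local hypothesis.
(Monodromy operators modulo $\ell$ are defined in Section~\ref{subsec:systems}.)

\begin{thmA}   \label{thm:ram}
 Let $v$ be any finite place of $F$. Then for almost all $\io$:
 \begin{enumerate}[\rm(a)]
  \item the monodromy operators of $r_\io$ and $\bar r_\io$ at $v$ have the
   same Jordan blocks;
  \item $r_\io$ and $\bar r_\io$ have the same Artin conductor at $v$; and
  \item $H^2(G_{F_v},\ad\bar r_\io)=0$.
 \end{enumerate}
 In particular, for almost all $\io$ the prime-to-$\ell$ conductor of
 $\bar r_\io$ is the conductor of~$\pi$.
\end{thmA}

\noindent
Together these give all parts of the conjecture in \cite{LTXZZ} when $\pi$ has a
square-integrable component; see Corollary~\ref{cor:rigid}. For other $\pi$ we
do not prove irreducibility in general, and only restrict the dimensions of the
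constituents (Proposition~\ref{prop:dim}).

If $\pi_v$ is a twist of the Steinberg representation, we can also determine the
image. Choose a number field $M\subset\CC$ over whose completions all the
$r_\io$ are defined \cite[Lemma~5.3.1]{BLGGT}. Let $\Gamma_\ell$ be the image of
$G_F$ in $\GL_n(M\otimes\QQ_\ell)\le\GL_{n[M:\QQ]}(\QQ_\ell)$, and let
$\bD_\ell$ be the derived group of the identity component of its Zariski
closure.

\begin{thmA}   \label{thm:image}
 Assume that some $\pi_v$ is a twist of the Steinberg representation. Then one
 of the subgroups
 $$\operatorname{Sym}^{n-1}\SL_2,\quad G_2\ (n=7),\quad \SO_n\ (n\text{ odd}),
   \quad\Sp_n\ (n\text{ even}),\quad\SL_n$$
 of $\SL_n$, say $H$, has the following properties for almost all $\io$:
 \begin{enumerate}[\rm(a)]
  \item the Zariski closure of $r_\io(G_F)$ has derived group conjugate to $H$;
  \item up to conjugacy, $\bar r_\io(G_F)$ lies in $\Fl^\times H(\Fl)$ and
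   contains the image of $\tilde H(\FF_q)$, for some power $q$ of $\ell$ and
   some $\FF_q$-form $\tilde H$ of the simply connected cover of $H$; and
  \item the preimage of $\Gamma_\ell$ in $\bD_\ell^{\rm sc}(\QQ_\ell)$ is a
   hyperspecial maximal compact subgroup.
 \end{enumerate}
\end{thmA}

Questions of this kind go back to Serre, who treated elliptic curves with
non-integral $j$-invariant in \cite{Se68} and all elliptic curves without
complex multiplication in \cite{Se72}. Under the hypothesis of
Theorem~\ref{thm:irr}, Taylor and Yoshida \cite{TY} showed that $r_\io$ is
irreducible for $v\nmid\ell$. Residual irreducibility then follows for a set of
primes of density one by Patrikis, Snowden and Wiles \cite{PSW}; see also
\cite{BH}. For almost all primes it has been known when the monodromy group is
of type $A$, and for $F=\QQ$ and $n\le6$, by work of Hui \cite{Hui}; for systems
of type $G_2$ see Dai \cite{Dai}. With no restriction on $n$ or on the type, it
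was known when some $\pi_v$ is supercuspidal \cite[\S4.2]{LTXZZ}, a hypothesis
also made in \cite[Thm.~5.2.3]{PW}. In that case the decomposition group at $v$
is already irreducible. For every other square-integrable $\pi_v$ it is
reducible, and the difficulty is that its monodromy might degenerate modulo
infinitely many primes. Larsen \cite{Lar} proved the maximality property in
Theorem~\ref{thm:image}(c) for a density one set of primes, and conjectured it
for all large primes for systems of geometric origin. Hui and Larsen obtained it
in type $A$ and for abelian and hyperk\"ahler varieties \cite{HL16,HL20}.
\medskip

Our starting point is the method by which Malle and Testerman \cite[\S3]{MT}
show that a reductive subgroup of $\SL(V)$ containing a regular unipotent
element, whose identity component is not a torus, is irreducible in positive
characteristic. They follow the Jordan blocks of that element through the
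submodules and quotients of a possibly non-semisimple module, and compare with
what the group permits on each composition factor. We do the same for a Galois
group, with class field theory in place of their results on extensions. The
class field theory argument is modelled on \cite{Se72}.

To begin this process one needs a single lattice on whose reduction the Jordan
blocks survive. We find it in the cohomology of the Shimura varieties studied by
Caraiani \cite{Car}, following \cite{TY}. Its existence is an instance of the
torsion analogue of the weight-monodromy conjecture, which was formulated by Ito
and proved for other classes of varieties in \cite{Ito,IZ}. As in \cite{Ito}, we
rely on a theorem of Gabber \cite{Gab}. Theorem~\ref{thm:image} uses the
classification of connected overgroups of regular unipotent elements
\cite{SS,TZ}, which Kret and Shin \cite{KS} applied in a similar way in
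characteristic~$0$.
\medskip

Section~\ref{sec:prelim} contains the preliminaries. The passage from one lattice
to its composition factors is made in Section~\ref{sec:factors}, and the lattice
is constructed in Section~\ref{sec:square}. Theorems~\ref{thm:irr}
and~\ref{thm:ram} are completed in Section~\ref{sec:irr}, and
Theorem~\ref{thm:image} is proved in Section~\ref{sec:St}.

\section{Preliminary results}   \label{sec:prelim}

Frobenius elements are geometric, and correspond to uniformisers under the Artin
map. We regard $\overline\QQ$ as a subfield of $\CC$. The \emph{reduction} of
$\alpha\in\overline\QQ$ is the image of $\io(\alpha)$ in $\Fl$, when this is
defined. The following observation will be used without further comment.

\begin{rem}
 A non-zero algebraic number has non-zero reduction for almost all $\io$. So two
 algebraic numbers whose reductions agree for infinitely many $\ell$ (and some
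 $\io$ for each of these) are equal.
\end{rem}

\subsection{Jordan forms and weights}

A \emph{graded module} is a finite-dimensional vector space
$V=\bigoplus_{i\in\ZZ}V_i$ over some field, together with an endomorphism $N$
such that $NV_i\subseteq V_{i-2}$. It is \emph{pure of weight $w$} if
$N^i:V_{w+i}\to V_{w-i}$ is bijective for all $i\ge0$. Direct summands and
extensions of pure modules of weight $w$ are pure of weight $w$. If $V$ is pure,
then $V_{w+i}=(V_{w+i}\cap\ker N^{i+1})\oplus NV_{w+i+2}$ for $i\ge0$. Hence $V$
is a direct sum of graded Jordan blocks, where a block of size $i+1$ runs from
degree $w+i$ to degree $w-i$.

Part (a) of the next result is modelled on \cite[Lemma~1.4]{TY}.

\begin{lem}   \label{lem:pure}
 Let $V$ be pure of weight $w$.
 \begin{enumerate}[\rm(a)]
  \item If $U\le V$ is a graded submodule with $\sum_i(i-w)\dim U_i=0$, then $U$
   and $V/U$ are pure of weight $w$.
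  \item Let $V'$ be a graded module over any field, with $\dim V'_i=\dim V_i$
   for all $i$. Then $V'$ is pure of weight $w$ if and only if $N$ has the same
   Jordan blocks on $V'$ as on $V$.
  \item An endomorphism of $V$ of degree $2$ commuting with $N$ is zero.
 \end{enumerate}
\end{lem}

\begin{proof}
In (a), the maps $N^i:U_{w+i}\to U_{w-i}$ are injective. So every term of
$\sum_{i>0}i(\dim U_{w+i}-\dim U_{w-i})$ is at most $0$. As the sum vanishes, all
these maps are bijective, and then so are the induced maps on $V/U$.

For (b), the map $N^j:V_i\to V_{i-2j}$ is injective if $i-w\ge j$ and surjective
if $i-w\le j$, so it has the largest rank allowed by the dimensions. Likewise
$V'$ is pure if and only if all the corresponding maps have largest possible
rank. Summing over $i$, this holds if and only if each $N^j$ has the same rank
on $V'$ as on $V$.

In (c), let $f$ be the endomorphism and let $x\in V_{w+i}$ generate a Jordan
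block of size $i+1$. Then $f(x)\in V_{w+i+2}$ is killed by $N^{i+2}$, so it is
zero.
\end{proof}

\begin{lem}   \label{lem:square}
 Let $V$ be a graded module with $\dim V_{w+i}=\dim V_{w-i}$ for all $i$. If
 $V\otimes V$, with the operator $N\otimes1+1\otimes N$, is pure of weight $2w$,
 then $V$ is pure of weight $w$.
\end{lem}

\begin{proof}
Let $x\in V_{w+i}$ with $N^ix=0$. Then $x\otimes x$ has degree $2w+2i$ and is
killed by $(N\otimes1+1\otimes N)^{2i}$. So $x=0$.
\end{proof}

\subsection{Pure systems and their reductions}   \label{subsec:systems}

Let $K$ be a number field. A \emph{pure system of weight $w$} over $K$ is a
family of continuous semisimple representations $\rho_\io$ of $G_K$ over $\Ql$
with the following properties.
\begin{enumerate}
 \item[(P1)] For each finite place $y$ there is a complex Weil--Deligne
  representation $\cD_y$, unramified for all but finitely many $y$, such that
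  $\io\cD_y$ is the Frobenius semisimplification of the Weil--Deligne
  representation of $\rho_\io$ at $y$ whenever $y\nmid\ell$. The eigenvalues of
  a Frobenius lift on $\cD_y$ are algebraic numbers of absolute values
  $q_y^{i/2}$ with $i\in\ZZ$, and the grading by $i$ makes $\cD_y$ pure of
  weight $w$.
 \item[(P2)] There is a constant $C$ such that, for almost all $\io$, $\rho_\io$
  is crystalline at the places above $\ell$, with Hodge--Tate weights in
  $[-C,C]$.
\end{enumerate}
The family $(r_\io)$ is a pure system, and its $\cD_v$ is the Langlands parameter
of $\pi_v\otimes|\det|^{(1-n)/2}$; see \cite[Thm.~2.1.1]{BLGGT}. Algebraic Hecke
characters also give pure systems. Restrictions to finite extensions and tensor
products of pure systems are pure.

Fix a pure system and a finite place $y$. Choose a finite Galois extension
$E/K_y$ whose inertia group $I_E$ acts trivially on $\cD_y$. Choose also a
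Frobenius lift $\vhi\in W_E$, and an element $t\in I_E$ lifting a topological
generator of tame inertia. Let $\Omega$ be the set of eigenvalues of $\vhi$ on
$\cD_y$, and $q_E$ the order of the residue field of $E$.

Let $V$ be a continuous $\Fl[G_K]$-module, of dimension bounded independently of
$\io$, whose composition factors all occur in $\bar\rho_\io$. For almost all
$\io$ we make $V$ a graded module as follows. The group $I_E$ acts unipotently,
hence through its maximal pro-$\ell$ quotient, which is generated by $t$. The
\emph{monodromy operator} is $N=\log t$. It satisfies $gNg^{-1}=|g|N$ for
$g\in W_{K_y}$, where $|\cdot|$ is the cyclotomic character, so
$|\vhi|=q_E^{-1}$. The elements of $\Omega\cup q_E\Omega\cup q_E^{-1}\Omega$ have
distinct non-zero reductions. We let $V_i$ be the sum of the generalised
eigenspaces of $\vhi$ for the reductions of those $\alpha\in\Omega$ with
$|\alpha|=q_E^{i/2}$. This construction respects submodules, quotients and
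tensor products, and it applies in the same way over $\Ql$. We call $V$
\emph{pure at $y$} if the resulting graded module is pure of weight $w$.

\begin{rem}   \label{rem:choice}
 By Lemma~\ref{lem:pure}(b), for almost all $\io$ the module $\bar\rho_\io$ is
 pure at $y$ if and only if $t$ has the same Jordan blocks on $\bar\rho_\io$ as
 on $\rho_\io$. If $E$ is replaced by an extension of ramification index $e$, the
 new element $t$ acts as the power $t^{eu}$ of the old one, for some
 $u\in\ZZ_\ell^\times$. This has the same Jordan blocks when $\ell\nmid e$. So we
 may enlarge $E$ whenever convenient.
\end{rem}

\subsection{Some results on tame inertia}

Let $z$ be a place of $K$ above $\ell$. We call an $\Fl$-valued character of the
inertia group $I_z$ \emph{$C$-bounded} if it has the form
$\prod_{j=0}^{f-1}\omega_f^{c_j\ell^j}$ with all $|c_j|\le C$, where $\omega_f$ is
a fundamental character of level $f$. Here $f$ may be replaced by any multiple.
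So the product or quotient of a $C$-bounded and a $C'$-bounded character is
$(C+C')$-bounded.

\begin{lem}   \label{lem:tame}
 Assume that $K_z/\QQ_\ell$ is unramified and $\ell>2C+1$.
 \begin{enumerate}[\rm(a)]
  \item For given $f$, a $C$-bounded character determines the $c_j$.
  \item If a character of $G_{K_z}$ is $C$-bounded on $I_z$, the corresponding
   character of $\mathcal O_z^\times$ is $u\mapsto\prod_\tau\tau(\bar u)^{-k_\tau}$
   with $|k_\tau|\le C$. Here $\tau$ runs over the embeddings of the residue field
   into $\Fl$.
  \item The $I_z$-composition factors of the reduction of a crystalline
   representation with Hodge--Tate weights in $[-C,C]$ are $C$-bounded.
 \end{enumerate}
\end{lem}

\begin{proof}
If $|d_j|\le2C$ and $\ell^f-1$ divides $\sum d_j\ell^j$, then this sum is zero
because of its size, and then all $d_j$ are zero. This gives (a). In (b), the
restriction to $I_z$ equals its own $q_z$th power. So by (a) the $c_j$ are
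periodic, and we may take $f=[K_z:\QQ_\ell]$. The claim now follows from the
description of $\omega_f$ by local class field theory. Part (c) follows from
\cite[Thm.~5.3]{FL} after a Tate twist.
\end{proof}

\section{Composition factors of pure systems}   \label{sec:factors}

In this section $(\rho_\io)$ is a pure system of weight $w$ over $K$, $y$ is a
finite place of $K$, and $E,\vhi,t$ are as in Section~\ref{subsec:systems}. We
first show that every composition factor of $\bar\rho_\io$ has average weight $w$
at $y$.

\begin{prop}   \label{prop:det}
 For almost all $\io$, each composition factor $U$ of $\bar\rho_\io$ satisfies
 $\sum_i(i-w)\dim U_i=0$.
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples $(\io,U)$ with
$\ell\to\infty$. Fix a place $x$ at which $\cD_x$ is unramified. Passing to a
subsequence, we may assume that $b=\dim U$ and $s=\sum_ii\dim U_i$ are constant,
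with $s\ne bw$. We may also assume that $\det(\vhi\mid U)$ and
$\det(\mathrm{Frob}_x\mid U)$ are the reductions of fixed algebraic numbers
$\beta$ and $\gamma$, each a product of $b$ Frobenius eigenvalues, with
$$|\beta|=q_E^{s/2},\qquad|\gamma|=q_x^{bw/2}.$$

Let $\chi$ be the id\`ele class character corresponding to $\det U$. By (P1)
there is an even $m>0$, independent of $\io$, such that $\chi^m$ is unramified
outside $\ell$ and trivial at the infinite places. For large $\ell$, the
embeddings $\sigma:K\to\CC$ correspond bijectively under $\io$ to the embeddings
into $\Fl$ of the residue fields above $\ell$. So by (P2) and
Lemma~\ref{lem:tame} there are integers $k_\sigma$ with $|k_\sigma|\le bC$ such
that, for $\alpha\in K^\times$ prime to $\ell$, the element
$\prod_{z|\ell}\chi_z(\alpha)^{-1}$ is the reduction of
$$\theta(\alpha):=\prod_\sigma\sigma(\alpha)^{k_\sigma}.$$
Passing to a subsequence once more, we may assume that the $k_\sigma$ are
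constant. As $\chi$ is trivial on $K^\times$,
$$\prod_{z\nmid\ell\infty}\chi_z(\alpha)^m\quad\text{is the reduction of}\quad
  \theta(\alpha)^m.\leqno(*)$$

If $\alpha$ is a global unit, the left-hand side is $1$. This holds for
infinitely many $\ell$, so $\theta(\alpha)^m=1$. Thus the linear form
$\sum k_\sigma\log|\sigma(\alpha)|$ vanishes on the units. By Dirichlet's unit
theorem there is then a real number $c$ with
$|\theta(\alpha)|=|N_{K/\QQ}(\alpha)|^{c/2}$ for all $\alpha\in K^\times$.

Let $\kappa$ be the class number of $K$, and let $\alpha_x,\alpha_y$ generate the
$\kappa$th powers of the prime ideals $x,y$. Write $q_E=q_y^f$. Applying $(*)$ to
these two elements for infinitely many $\ell$ gives
$$\gamma^{\kappa m}=\theta(\alpha_x)^m,\qquad
  \beta^{\kappa m}=\theta(\alpha_y)^{fm}.$$
Taking absolute values, we get $bw=c$ from the first equation and $s=c$ from the
second. This is a contradiction.
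\end{proof}

In general, Jordan blocks break up when one passes to composition factors. In our
situation this does not happen.

\begin{prop}   \label{prop:factors}
 Let $a\ge1$. Assume that for almost all $\io$ there is a continuous
 representation of $G_K$ on a free $\Zl$-module $L$ such that $L\otimes\Ql$ has
 semisimplification $\rho_\io^{\oplus a}$, and $t$ has the same Jordan blocks on
 $L\otimes\Ql$ and on $L\otimes\Fl$. Then for almost all $\io$ every composition
 factor of $\bar\rho_\io$ is pure at $y$.
\end{prop}

\begin{proof}
The module $L\otimes\Ql$ is an iterated extension of direct summands of
$\rho_\io$, so it is pure at $y$. By Lemma~\ref{lem:pure}(b), so is
$V=L\otimes\Fl$. Let $U\le V$ be an irreducible $G_K$-submodule. By
Proposition~\ref{prop:det} and Lemma~\ref{lem:pure}(a), both $U$ and $V/U$ are
pure at $y$. By induction all composition factors of $V$ are pure at $y$, and
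these are the composition factors of $\bar\rho_\io$.
\end{proof}

\section{The case of the tensor square}   \label{sec:square}

Here we verify the hypothesis of Proposition~\ref{prop:factors} for a twist of
$r_\io\otimes r_\io$, and deduce Theorem~\ref{thm:ram}(a). We fix a finite place
$v$ of $F$, of residue characteristic $p$. Cohomology is always taken over an
algebraic closure of the base field.

Recall that a nilpotent endomorphism $\nu$ of an object in an abelian category
has a unique finite increasing \emph{monodromy filtration} $M_\bullet$ such that
$\nu M_k\subseteq M_{k-2}$ and $\nu^k:\gr_k\to\gr_{-k}$ is an isomorphism for all
$k\ge0$ \cite[1.6.1]{Del}. By uniqueness it is preserved by exact functors. On a
vector space, the dimensions of the $\gr_k$ determine the Jordan blocks of $\nu$.

\subsection{The geometric input}

We use the following results of Caraiani. In \cite{Car}, see Section~2 for (1),
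Section~4 for (2), and Sections~5 and~7 for (3) and~(4).

\begin{thm}   \label{thm:Car}
 There are a finite extension $K/F$, a place $y|v$ of $K$, an algebraic Hecke
 character $\psi$ of $K$, a smooth projective variety $Z$ over $K$ with a
 projective model $\cZ$ over $\mathcal O_y$, an integer $\delta$, and a
 $\CC$-linear combination $h=\sum z_i\gamma_i$ of finite \'etale correspondences
 on $Z$, with the following properties.
 \begin{enumerate}[\rm(1)]
  \item \'Etale locally, $\cZ$ is a product of two strictly semistable schemes.
   Its special fibre has smooth projective closed strata $Z_{S,T}$, indexed by
   non-empty subsets $S,T\subseteq\{1,\ldots,n\}$, of codimension
   $c(S,T)=|S|+|T|-2$. Locally, $Z_{S,T}$ is the product of an intersection of
   $|S|$ components in the first factor and of $|T|$ components in the second. The
   $\gamma_i$ extend to finite \'etale correspondences on $\cZ$ preserving each
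   stratum.
  \item For $\ell\ne p$, each graded piece of the monodromy filtration of the
   nearby cycles $R\Psi\Ql$ is a direct sum of Tate twists of complexes
   $(\Ql)_{Z_{S,T}}[-c(S,T)]$, compatibly with the $\gamma_i$.
 \end{enumerate}
 Moreover, for one $\io$ with $\ell\ne p$:
 \begin{enumerate}
  \item[\rm(3)] the eigenvalues of $h$ on $H^j(Z_{S,T},\Ql)$ lie in $\{0,1\}$,
   and $1$ occurs only if $j=\delta-c(S,T)$; and
  \item[\rm(4)] the generalised $1$-eigenspace of $h$ on $H^\delta(Z,\Ql)$ has
   semisimplification $\rho_\io^{\oplus a}$ for some $a\ge1$, where
   $\rho_\io=(r_\io\otimes r_\io)|_{G_K}\otimes\psi_\io$.
 \end{enumerate}
\end{thm}

Let us translate from the notation of \cite{Car}. After a base change and a twist
we may assume that $F$ is imaginary and $\pi$ is conjugate self-dual, as in
\cite[\S1]{BLGHT}. After a further soluble base change, one takes a compact
unitary Shimura variety $X$ of dimension $2n-2$, with Iwahori level at two places
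above $v$, and a local system $\mathcal L_\xi$ on it. Then $Z$ is the $m_\xi$th
power of the universal abelian scheme over $X$, and $\delta=m_\xi+2n-2$. A linear
combination $a_\xi$ of \'etale endomorphisms acts on cohomology as a projector
onto the cohomology of $\mathcal L_\xi$, shifted by $m_\xi$ and Tate twisted.

Caraiani shows that the $\pi$-part of the cohomology of $\mathcal L_\xi$ on each
closed stratum of $X$ lies in the middle degree, and that on the generic fibre it
gives a multiple of a twist of the tensor square. Only finitely many simple
modules for the Hecke algebra away from $p$ occur in these groups. So some Hecke
operator acts as $1$ on those belonging to $\pi$ and as $0$ on the others. Its
product with $a_\xi$ is our $h$.

\begin{lem}   \label{lem:indep}
 The $z_i$ can be chosen in $\overline\QQ$ so that {\rm(3)} and {\rm(4)} hold, with
 the same $a$, for every $\io$ with $\ell\ne p$.
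\end{lem}

\begin{proof}
By Katz and Messing \cite[Thm.~2]{KM}, an algebraic correspondence on a smooth
projective variety over a finite field has rational trace on each $\ell$-adic
cohomology group, independent of $\ell$. We apply this to the words in the
$\gamma_i$ on the strata, and to $\gamma_i\mathrm{Frob}_x$ on the reduction of $Z$
at $x$, for $x$ outside a finite set of places. It follows that the coefficients
of the characteristic polynomial of $h$ on $H^j(Z_{S,T},\Ql)$, and the traces of
$h\,\mathrm{Frob}_x$ on $H^\delta(Z,\Ql)$ for $x\nmid\ell$, are polynomials in the
$z_i$ with rational coefficients independent of $\ell$.

Whenever (3) holds, (2) shows that $h$ has only the eigenvalues $0$ and $1$ on
$H^\delta(Z,\Ql)$. As $h$ commutes with $G_K$, the trace of $h\,\mathrm{Frob}_x$
is then the trace of $\mathrm{Frob}_x$ on the generalised $1$-eigenspace. So by
(3) and (4), all the above polynomials take algebraic values at the given point
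$(z_i)$. By the Nullstellensatz they take the same values at some point with
coordinates in $\overline\QQ$. For that point (3) holds for every $\io$ with
$\ell\ne p$, and (4) follows by the Chebotarev density theorem.
\end{proof}

\subsection{Integral nearby cycles}

In this subsection $t\in I_{K_y}$ lifts a topological generator of tame inertia.

\begin{lem}   \label{lem:nearby}
 For all but finitely many $\ell$, the complex $R\Psi\ZZ_\ell$ on the special fibre
 of $\cZ$ is a shifted perverse sheaf on which inertia acts unipotently, and the
 graded pieces $\gr_k$ of the monodromy filtration of $t-1$ have torsion-free
 cohomology.
\end{lem}

\begin{proof}
For a strictly semistable scheme, $R\Psi\ZZ_\ell$ is a shifted perverse sheaf
whose monodromy filtration is described by Rapoport--Zink \cite{RZ} and Saito
\cite[\S2.2]{Sai}. Inertia acts trivially on the associated graded object, and
this object is
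$$\bigoplus_SJ_{|S|}\otimes(\ZZ_\ell)_{Y_S}[1-|S|].$$
Here $Y_S$ runs over the intersections of components of the special fibre, $J_s$
is the graded abelian group with one generator in each of the degrees
$s-1,s-3,\ldots,1-s$, and $t-1$ sends each generator to the next and the last one
to zero.

For a product of two such schemes, $R\Psi\ZZ_\ell$ is the external tensor product
of the two complexes \cite[Thm.~4.7]{Ill}. Its tensor product filtration has
associated graded object
$$\bigoplus_{S,T}(J_{|S|}\otimes J_{|T|})\otimes
  (\ZZ_\ell)_{Y_S\times Y'_T}[-c(S,T)],$$
on which $t-1$ induces the sum $\nu$ of the two operators. By the representation
theory of $\mathfrak{sl}_2$, the map $\nu^k$ from degree $k$ to degree $-k$ of
$J_s\otimes J_{s'}$ has non-zero determinant. Exclude the primes dividing one of
these integers for some $s,s'\le n$. Then the tensor product filtration is the
monodromy filtration.

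Perversity is an \'etale local property, and morphisms of perverse sheaves glue.
So by Theorem~\ref{thm:Car}(1) the first assertion holds, and each $\gr_k$ is
\'etale locally a direct sum of complexes $(\ZZ_\ell)_{Z_{S,T}}[-c(S,T)]$. There
are no non-zero morphisms between such complexes on different strata, so the
local decompositions according to $(S,T)$ glue. Hence
$$\gr_k=\bigoplus_{S,T}\mathcal F_{S,T,k}[-c(S,T)]$$
with $\mathcal F_{S,T,k}$ lisse and torsion-free on $Z_{S,T}$. By
Theorem~\ref{thm:Car}(2) these sheaves become geometrically constant after
tensoring with $\Ql$, so they are geometrically constant. Finally, by Gabber
\cite{Gab}, a smooth projective variety over an algebraically closed field has
torsion-free $\ZZ_\ell$-cohomology for all but finitely many $\ell$. Applying this
to the finitely many strata gives the claim.
\end{proof}

\begin{prop}   \label{prop:lattice}
 The pure system $(\rho_\io)$ of Theorem~\ref{thm:Car} satisfies the hypothesis of
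 Proposition~\ref{prop:factors} at $y$.
\end{prop}

\begin{proof}
Choose $h$ as in Lemma~\ref{lem:indep}. For almost all $\io$ its coefficients are
integral and Lemma~\ref{lem:nearby} applies. The $\gamma_i$ are finite \'etale and
commute with $t$, so they respect the monodromy filtration $M_\bullet$ of
$R\Psi\ZZ_\ell$. Thus $h$ acts on the long exact sequences relating the groups
$H^j(M_k)\otimes\Zl$ and $H^j(\gr_k)\otimes\Zl$.

The latter groups are torsion-free. So by (2) and (3) a power of $h(h-1)$ kills
them, and hence also kills the former. Every group in these sequences is therefore
the direct sum of a $0$-part and a $1$-part, on which $h$ and $h-1$ respectively
are nilpotent, and taking $1$-parts is exact. Again by (2) and (3), the $1$-part
of $H^j(\gr_k)\otimes\Zl$ is zero for $j\ne\delta$. For $j=\delta$ it is a free
module, which we call $L_k$.

It follows that the $1$-part $L$ of $H^\delta(Z,\ZZ_\ell)\otimes\Zl$ is free, and
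is filtered with graded pieces $L_k$. The operator $t-1$ lowers this filtration by
$2$, and $(t-1)^k:L_k\to L_{-k}$ is an isomorphism. So the filtration induces the
monodromy filtration both on $L\otimes\Ql$ and on $L\otimes\Fl$. The graded pieces
have the same dimensions in the two cases, so $t$ has the same Jordan blocks on
both. As in Remark~\ref{rem:choice}, this persists when $K_y$ is replaced by $E$.
By (4), $L\otimes\Ql$ has semisimplification $\rho_\io^{\oplus a}$.
\end{proof}

We now obtain the main result of this section.

\begin{thm}   \label{thm:pure}
 For almost all $\io$, the module $\bar r_\io$ is pure at $v$.
\end{thm}

\begin{proof}
Choose $E\supseteq K_y$, Galois over $F_v$, such that $I_E$ acts trivially on
$\cD_v$ and on $\psi$. By Propositions~\ref{prop:lattice} and~\ref{prop:factors},
for almost all $\io$ every $G_K$-composition factor of
$\bar r_\io\otimes\bar r_\io\otimes\bar\psi_\io$ is pure at $y$. Hence so is this
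module itself. The character $\bar\psi_\io$ only shifts the grading, so
$\bar r_\io\otimes\bar r_\io$ is pure of weight $2w$, where $w$ is the weight of
$(r_\io)$. The graded pieces of $\bar r_\io$ have the same dimensions as those of
$\cD_v$, so Lemma~\ref{lem:square} applies.
\end{proof}

By Remark~\ref{rem:choice}, this proves Theorem~\ref{thm:ram}(a).

\section{Conductors and irreducibility}   \label{sec:irr}

We keep the place $v$, and write $\cD_v=\cD^1\oplus\cdots\oplus\cD^s$ as a sum of
indecomposable Weil--Deligne representations, of dimensions $n_1,\ldots,n_s$. Thus
$s=1$ if and only if $\pi_v$ is essentially square-integrable. The kernel $\tau_j$
of $N$ on $\cD^j$ is an irreducible representation of $W_{F_v}$, and as a
$W_{F_v}$-module $\cD^j$ is a sum of $m_j=n_j/\dim\tau_j$ twists of $\tau_j$. By
purity, $\tau_j$ lies in degree $w+1-m_j$. Each $\tau_j$ is an unramified twist of
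a representation with finite image. So its reduction $\bar\tau_j$ is irreducible
for almost all $\io$.

\begin{lem}   \label{lem:kernel}
 For almost all $\io$, the $W_{F_v}$-composition factors of the kernel of $N$ on
 $\bar r_\io$ are $\bar\tau_1,\ldots,\bar\tau_s$.
\end{lem}

\begin{proof}
Put $V=\bar r_\io$ and $V'=V\otimes|\cdot|^{-1}$. Then $V'_i=V_{i-2}$, and
$N:V\to V'$ is a homomorphism of $W_{F_v}$-modules which preserves degrees. Each
composition factor of $V$ or $V'$ lies in a single degree. Write $[V]_i$ for the
sum, in the Grothendieck group, of the factors of degree $i$. By
Theorem~\ref{thm:pure}, $N$ is surjective in degrees $i\le w$ and injective in
degrees $i>w$. Hence
$$[\ker N]=\sum_{i\le w}\bigl([V]_i-[V']_i\bigr).$$
The same formula holds for $\cD_v$, and its right-hand side commutes with
reduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Part (a) has been shown. The Artin conductor of a representation $V$ at $v$ is
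$\dim V-\dim V^{I_v}$ plus the Swan conductor. The latter is unchanged by
reduction, as wild inertia is a pro-$p$ group. Moreover
$V^{I_v}=(\ker N)^{I_v/I_E}$. If $\ell\nmid[I_v:I_E]$, then by
Lemma~\ref{lem:kernel} this space has the same dimension for $r_\io$ and
$\bar r_\io$. This gives~(b). Applying it at the finitely many places where $\pi$
ramifies gives the last assertion of the theorem.

By local duality, $H^2(G_{F_v},\ad\bar r_\io)$ is dual to the space of
$G_{F_v}$-homomorphisms $f:\bar r_\io\to\bar r_\io\otimes|\cdot|$. As an
endomorphism of $\bar r_\io$, such an $f$ commutes with $N$ and satisfies
$\vhi f=q_Ef\vhi$. So it has degree $2$, and it vanishes by Theorem~\ref{thm:pure}
and Lemma~\ref{lem:pure}(c). This gives (c).
\end{proof}

\begin{prop}   \label{prop:dim}
 For almost all $\io$, the dimension of any $G_F$-submodule of $\bar r_\io$ is
 $\sum_{j\in J}n_j$ for some $J\subseteq\{1,\ldots,s\}$.
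\end{prop}

\begin{proof}
A submodule $U$ is a direct summand, so it is pure at $v$ by
Theorem~\ref{thm:pure}. By Lemma~\ref{lem:kernel}, the composition factors of
$U\cap\ker N$ are the $\bar\tau_j$ with $j$ in some subset $J$. Now $U$ is a sum of
graded Jordan blocks, and a block ending in degree $w+1-m$ has size $m$. Hence
$\dim U=\sum_{j\in J}m_j\dim\tau_j=\sum_{j\in J}n_j$.
\end{proof}

\begin{lem}   \label{lem:cyc}
 For almost all $\io$, if $\bar r_\io$ is irreducible then so is its restriction
 to $G_{F(\zeta_\ell)}$.
\end{lem}

\begin{proof}
Suppose the restriction is reducible. By Clifford theory,
$\bar r_\io\cong\bar r_\io\otimes\chi$ for some character $\chi\ne1$ of the cyclic
group $\operatorname{Gal}(F(\zeta_\ell)/F)$. Taking determinants gives $\chi^n=1$.
Let $z$ be a place above $\ell$, with $\ell$ large. Then $\chi|_{I_z}$ is a quotient
of two composition factors of $\bar r_\io|_{I_z}$, so it is $2C$-bounded, say with
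exponents $c_j$. Lemma~\ref{lem:tame}(a) applied to $\chi^n$ gives $nc_j=0$ for all
$j$, so $\chi$ is unramified at $z$. But $F(\zeta_\ell)/F$ is totally ramified at
$z$, a contradiction.
\end{proof}

Theorem~\ref{thm:irr} follows from Proposition~\ref{prop:dim} with $s=1$ and
Lemma~\ref{lem:cyc}.

\begin{cor}   \label{cor:rigid}
 Let $F$ be imaginary, and let $\pi$ be conjugate self-dual and square-integrable
 at some finite place. Then \cite[Conj.~4.2.1]{LTXZZ} holds for $\pi$.
\end{cor}

\begin{proof}
The first two parts of the conjecture are Theorem~\ref{thm:irr}. The third asserts
that for almost all $\io$ the polarised extension of $\bar r_\io$ to $G_{F^+}$ is
rigid, with respect to a fixed finite set of places of the maximal totally real
subfield $F^+$ containing the ramified ones. The conditions at the places outside
this set hold for large $\ell$ by (P1) and (P2). At a place $u$ in the set, the
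condition is that every lifting is minimally ramified. For odd $\ell$,
Theorem~\ref{thm:ram}(c) gives $H^2(G_{F^+_u},\ad\bar r_\io)=0$. So the lifting ring
at $u$ is a power series ring in $n^2$ variables. Its minimally ramified quotient is
formally smooth of the same dimension \cite[\S3.4]{LTXZZ}, so the two rings
coincide.
\end{proof}

\section{The Steinberg case}   \label{sec:St}

We now assume that $\pi_v$ is a twist of the Steinberg representation, and that
$\ell$ is sufficiently large. By Theorem~\ref{thm:ram}(a), both $r_\io(t)$ and
$\bar r_\io(t)$ are regular unipotent. We write $P_x\in M[X]$ for the characteristic
polynomial of $\mathrm{Frob}_x$ at an unramified place $x$.

We use three known results. First, in characteristic $0$ or $\ell>n$, a connected
reductive subgroup of $\SL_n$ containing a regular unipotent element is conjugate to
one of the groups listed in Theorem~\ref{thm:image}; see \cite{SS} and
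\cite[Thm.~1.4]{TZ}. Second, let $\Delta\le\GL_d(\FF_\ell)$ with $\ell$ large in terms
of $d$, and let $\Delta^+$ be the subgroup generated by its unipotent elements $u$.
By Nori \cite[Thm.~B]{Nor} we have $\Delta^+=\bS(\FF_\ell)^+$, where $\bS$ is the
algebraic group generated by the one-parameter groups $z\mapsto\exp(z\log u)$. Third,
if $\mathcal G$ is a simply connected semisimple group over $\ZZ_\ell$ and
$\ell\ge7$, then no proper closed subgroup of $\mathcal G(\ZZ_\ell)$ maps onto
$\mathcal G(\FF_\ell)$ \cite[Thm.~1.3]{Vas}.

\subsection{The type of the image}

Once repetitions are removed, the groups in the list form a chain up to conjugacy,
with strictly increasing ranks. Each member $H'$ has normaliser $\Gm H'$ in $\GL_n$.
Let $\mathcal C(H')$ be the set of characteristic polynomials of elements of
$\Gm H'$. It is the image of a subtorus of the diagonal torus under a finite morphism
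defined over $\ZZ$. So it is closed, of dimension $\operatorname{rank}H'+1$, and is
given by integral equations which do not depend on the characteristic. We define $H$
to be the smallest member of the chain such that $P_x\in\mathcal C(H)$ for all~$x$.

Let $\bar H_\io$ be the group generated by all $\exp(z\log u)$, with $z\in\Fl$ and
$u\in\bar r_\io(G_F)$ unipotent.

\begin{lem}   \label{lem:type}
 Theorem~\ref{thm:image}{\rm(a)} holds. Moreover, for almost all $\io$ the group
 $\bar H_\io$ is conjugate to a member of the chain containing $H$, and
 $\bar r_\io(G_F)\le\Gm\bar H_\io$.
\end{lem}

\begin{proof}
The Zariski closure $G_\io$ of $r_\io(G_F)$ is reductive. The derived group $H_\io$ of
$G_\io^\circ$ contains $r_\io(t)$, so it is in the list, and $G_\io\le\Gm H_\io$. Hence
$H_\io$ contains a conjugate of $H$. By the Chebotarev density theorem all
characteristic polynomials of $G_\io$ lie in $\mathcal C(H)$, so
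$\mathcal C(H_\io)\subseteq\mathcal C(H)$. Comparing ranks gives (a).

The unipotent elements of $\bar r_\io(G_F)$ generate a normal subgroup, which acts
semisimply by Clifford's theorem. It contains an element with a single Jordan block,
so it is irreducible. Hence the connected group $\bar H_\io$ is irreducible, so
reductive, and it is in the list. It is normalised by $\bar r_\io(G_F)$. For each
member $H'<H$ of the chain some $P_x$ lies outside $\mathcal C(H')$, and the same
holds for its reduction for almost all $\io$. So $\bar H_\io$ is not conjugate to $H'$.
\end{proof}

\subsection{Maximality}

Fix one $\io$ for each $\ell$, and extend each embedding $\sigma:M\to\CC$ to an
automorphism of $\CC$. Over $\Ql$, the natural representation of
$\Gamma=\Gamma_\ell$ is $\bigoplus_\sigma r_{\io\sigma}$. Let
$\bar\Gamma\le\GL_{n[M:\QQ]}(\FF_\ell)$ be the reduction of $\Gamma$ with respect to
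a stable $\mathcal O_M\otimes\ZZ_\ell$-lattice. By Theorem~\ref{thm:irr}, its natural
representation over $\Fl$ is $\bigoplus_\sigma\bar r_{\io\sigma}$. Let $\bS$ be
Nori's group for $\bar\Gamma$, and put $\bD=\bD_\ell$.

Let $a_x\in M$ be the product of the sum of the roots of $P_x$ and the sum of their
inverses. Write $\sigma\sim\sigma'$ if $\sigma(a_x)=\sigma'(a_x)$ for all $x$. Let
$R$ be a set of representatives for this relation which contains the inclusion
$M\subset\CC$.

\begin{lem}   \label{lem:upper}
 We have $\dim\bD\le|R|\dim H$, and $[\Gamma,\Gamma]$ lies in the image of
 $\bD^{\rm sc}(\QQ_\ell)$.
\end{lem}

\begin{proof}
Over $\Ql$, the Zariski closure $\bG$ of $\Gamma$ lies in $\prod_\sigma\Gm H$, and
$\bD$ projects onto $H$ in each factor. If $\sigma\sim\sigma'$, then
$\ad r_{\io\sigma}\cong\ad r_{\io\sigma'}$, so the two maps $\bG\to H^{\rm ad}$ have
the same kernel. Thus $\bD\to\prod_{\sigma\in R}H^{\rm ad}$ has finite kernel, which
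gives the inequality.

Each simple factor of $\bD^{\rm ad}$ is identified with $H^{\rm ad}$ by one of the
projections. So $\bG$ acts on $\bD$ by inner automorphisms. By Schur's lemma the
centraliser of $\bD$ in $\bG$ is central, whence $\bG=\bD Z(\bG)$. The commutator map
of $\bG$ therefore factors through the commutator map
$\bD^{\rm ad}\times\bD^{\rm ad}\to\bD^{\rm sc}$, which is defined over $\QQ_\ell$.
\end{proof}

\begin{lem}   \label{lem:lower}
 For large $\ell$, the group $\bS$ is semisimple and
 $\dim\bS\ge\sum_{\sigma\in R}\dim\bar H_{\io\sigma}$.
\end{lem}

\begin{proof}
The group $\bS$ projects onto each $\bar H_{\io\sigma}$. So it has a faithful
semisimple module, and being generated by unipotent elements it is semisimple. The
projection to $\bar H_{\io\sigma}$ is non-trivial on exactly one simple factor
$\bS_\sigma$. Its differential is non-zero, since it sends $\log t$ to
$\log\bar r_{\io\sigma}(t)$. For large $\ell$ the Lie algebra of $\bS$ is the sum of
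those of its simple factors. So $\bS_\sigma\to\bar H_{\io\sigma}$ is an isogeny with
non-zero differential, and hence is central.

Suppose that $\bS_\sigma=\bS_{\sigma'}$. We obtain a $\bar\Gamma$-equivariant
isomorphism $\bar H_{\io\sigma}^{\rm ad}\cong\bar H_{\io\sigma'}^{\rm ad}$. So the two
groups are conjugate to the same member of the chain, and the projectivisations of
$\bar r_{\io\sigma}$ and $\bar r_{\io\sigma'}$ differ by an automorphism of its adjoint
group. Such an automorphism is inner, up to inverse transpose in the case of $\SL_n$.
It therefore preserves the function $g\mapsto\tr(g)\tr(g^{-1})$. Thus $\sigma(a_x)$ and
$\sigma'(a_x)$ have the same reduction for all $x\nmid\ell$, and for large $\ell$ this
forces $\sigma\sim\sigma'$. So the factors $\bS_\sigma$ with $\sigma\in R$ are distinct.
\end{proof}

We conclude with a comparison of orders, in the spirit of \cite{Lar}.

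\begin{proof}[Proof of Theorem~\ref{thm:image}]
By Nori's theorem, $\bar\Gamma^+$ is the image of $\bS^{\rm sc}(\FF_\ell)$. So it is
perfect, and its quotient $Q$ by its centre is a product of non-abelian simple groups.
We have $|Q|\ge c\,\ell^{\dim\bS}$, with $c>0$ independent of $\ell$.

Let $\Gamma^{\rm sc}$ be the preimage of $\Gamma$ in $\bD^{\rm sc}(\QQ_\ell)$. By
Lemma~\ref{lem:upper} its image in $\bar\Gamma$ contains $\bar\Gamma^+$, so some closed
subgroup of $\Gamma^{\rm sc}$ maps onto $Q$. Being compact, $\Gamma^{\rm sc}$ lies in a
parahoric subgroup $\mathcal G(\ZZ_\ell)$ of $\bD^{\rm sc}(\QQ_\ell)$. Let $\bP$ be the
reductive quotient of the special fibre of $\mathcal G$. The kernel of
$\mathcal G(\ZZ_\ell)\to\bP(\FF_\ell)$ is a pro-$\ell$ group, and $Q$ has no non-trivial
normal $\ell$-subgroup. So the image of $\Gamma^{\rm sc}$ in $\bP(\FF_\ell)$ has order at
least $|Q|$. Since $|\bP(\FF_\ell)|\le(\ell+1)^{\dim\bP}$, we get $\dim\bS\le\dim\bP$ for
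large $\ell$. With Lemmas~\ref{lem:type}--\ref{lem:lower} this gives
$$|R|\dim H\le\sum_{\sigma\in R}\dim\bar H_{\io\sigma}\le\dim\bS\le\dim\bP
  \le\dim\bD\le|R|\dim H.$$

So equality holds throughout. In particular $\bar H_\io$ is conjugate to $H$. Now
$\bS^{\rm sc}$ is a product of Weil restrictions of absolutely simple groups over finite
fields, and its projection to $\bar H_\io$ is a central isogeny on one geometric factor.
Together with Lemma~\ref{lem:type}, this gives (b).

Next, $\dim\bP=\dim\bD$ means that the special fibre of $\mathcal G$ is reductive. So
$\mathcal G(\ZZ_\ell)$ is hyperspecial, and $\bP$ is semisimple and simply connected. As
$\dim\bS=\dim\bP$, the image of $\Gamma^{\rm sc}$ has bounded index in $\bP(\FF_\ell)$.
The latter group is generated by $\ell$-elements, so it has no proper subgroup of index
less than $\ell$. Hence $\Gamma^{\rm sc}$ maps onto $\mathcal G(\FF_\ell)$ for large
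$\ell$, and therefore equals $\mathcal G(\ZZ_\ell)$. This proves (c).
\end{proof}

\end{document}
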